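\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hmu}{\widehat{\mu}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Wc}{W_{\mathrm{con}}}
\newcommand{\Ws}{W_{\mathrm{sol}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
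\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Power Fourier decay of self-affine measures]{Power Fourier decay of self-affine measures without splitting or proximality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a self-affine measure on $\R^d$, not a point mass, whose linear parts generate a strongly irreducible group $\Gamma$. We show that $\hmu$ has power decay as soon as $\Gamma$ is unbounded in $\PGL(d,\R)$, at a rate independent of the translations. This proves a conjecture of Li and Sahlsten, and also its non-proximal form for all systems that are not conjugate to self-similar ones. Without irreducibility, a self-affine measure not carried by a hyperplane has power decay if and only if one canonical projection of it, with virtually block conformal linear parts, does. It is Rajchman if and only if its largest projection with virtually solvable linear parts is. The proofs combine an elementary $\ell^q$ bound for $\hmu$ with non-concentration estimates for random walks on projective space.
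\end{abstract}

\maketitle

\section{Introduction and the main results}

\subsection{Power decay for strongly irreducible systems}

Consider finitely many maps $f_j(x)=A_jx+b_j$, $j\in\cA$, where $A_j\in\GL(d,\R)$, $\|A_j\|<1$ and $b_j\in\R^d$, together with weights $p_j>0$ of sum $1$. The \emph{self-affine measure} $\mu$ is the probability measure determined by $\mu=\sum_jp_jf_j\mu$, and its support $F$ is the \emph{self-affine set}. No separation condition is imposed in this paper. We study the behaviour at infinity of
\[\hmu(\xi)=\int e^{-2\pi i\xi\cdot x}\,d\mu(x),\qquad \xi\in\R^d.\]
The measure is \emph{Rajchman} if $\hmu(\xi)\to0$, and it has \emph{power decay} if $\hmu(\xi)=O(|\xi|^{-\alpha})$ for some $\alpha>0$.

Let $\Gamma=\langle A_j:j\in\cA\rangle$. This group is \emph{strongly irreducible} if it preserves no finite union of non-zero proper subspaces. Li and Sahlsten \cite{LS} proved that $\mu$ is Rajchman when $d\ge2$, $F$ is not a singleton, and $\Gamma$ is strongly irreducible and proximal. Using Li's spectral gap theorem \cite{Li}, they obtained power decay when the Zariski closure of $\Gamma$ is moreover connected and split over $\R$. They conjectured that these last two assumptions are unnecessary, and that proximality may be unnecessary too. Later work includes Rapaport's description of non-Rajchman self-similar systems \cite{Ra}, and results of Solomyak \cite{So} and Feng and Yi \cite{FY} on systems with a single linear part. As far as we know, the conjecture has remained open; see the accounts in \cite{Sa,FY}.

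\begin{theorem}\label{thm:main}
Suppose that $\Gamma$ is strongly irreducible and that its image in $\PGL(d,\R)$ is not relatively compact. There are $C,\alpha>0$, depending only on the matrices $A_j$ and the weights $p_j$, such that whenever $F$ is not a singleton,
\[|\hmu(\xi)|\le C\,\big(|\xi|\diam F\big)^{-\alpha},\qquad \xi\ne0 .\]
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(1)] For $d\ge2$ a proximal group is unbounded in $\PGL(d,\R)$, so Theorem \ref{thm:main} gives power decay under the hypotheses of \cite[Theorem 1.1]{LS}. The only strongly irreducible systems that it omits are those which become self-similar after a linear change of coordinates.
\item[(2)] New cases include the non-split Zariski closure $\R^*\mathrm{SO}(1,3)$, the disconnected one $\R^*\mathrm{O}(1,3)$, and the non-proximal one $\GL(2,\C)<\GL(4,\R)$.
\item[(3)] In \cite{LS} the exponent is shown to be independent of the translations under the strong separation condition. That condition is not needed here.
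\item[(4)] The consequences of power decay drawn in \cite{LS} carry over: $F$ has positive Fourier dimension and $\mu$ is $L^p$ improving.
\end{itemize}
\end{remark}

\subsection{Reducible linear parts}

We deduce Theorem \ref{thm:main} from a statement about arbitrary linear parts, which says in which directions decay can fail. Frequencies are moved by the transposes $B_j=A_j^\top$, which generate the group $G=\Gamma^\top$.

\begin{definition}
Let $G$ act linearly on a real vector space $V$. A non-zero subspace $U\subset V$ is \emph{conformal} if a finite index subgroup of $G$ preserves $U$ and acts on it by similarities of some inner product.

Put $W_0=\{0\}$, and let $W_{i+1}/W_i$ be the span of the conformal subspaces of $\R^d/W_i$. These $G$-invariant subspaces increase to a subspace $\Wc$. Let $\Ws$ be the largest $G$-invariant subspace of $\R^d$ on which $G$ acts as a virtually solvable group (see Section \ref{sec:subspaces}).
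\end{definition}

For a subspace $W$ let $M_W(R)=\sup\{|\hmu(\eta)|:\eta\in W,\ |\eta|\ge R\}$, with $M_{\{0\}}=0$. We call the linear parts \emph{projectively algebraic} if each $A_j$ is a scalar multiple of a matrix with algebraic entries.

\begin{theorem}\label{thm:general}
Suppose that $F$ is not contained in an affine hyperplane. There are $C,\alpha,\theta>0$ such that for $R=|\xi|\ge2$:
\begin{itemize}
\item[(i)] $|\hmu(\xi)|\le CR^{-\alpha}+M_{\Wc}(R^{1/2})$;
\item[(ii)] $|\hmu(\xi)|\le C\exp(-(\log R)^\theta)+M_{\Ws}(R^{1/2})$;
\item[(iii)] $|\hmu(\xi)|\le CR^{-\alpha}+M_{\Ws}(R^{1/2})$, provided that the linear parts are projectively algebraic.
\end{itemize}
\end{theorem}

The restriction of $\hmu$ to a $G$-invariant subspace $W$ is the Fourier transform of the orthogonal projection $\mu_W$ of $\mu$ to $W$, which is again self-affine. The following is therefore immediate, the conditions on $\mu_W$ being void when $W=\{0\}$.

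\begin{cor}\label{cor:iff}
Suppose that $F$ is not contained in an affine hyperplane. Then $\mu$ has power decay if and only if $\mu_{\Wc}$ does, and $\mu$ is Rajchman if and only if $\mu_{\Ws}$ is. For projectively algebraic linear parts, $\mu$ has power decay if and only if $\mu_{\Ws}$ does.
\end{cor}

Sahlsten \cite[Problems 4.10 and 4.11]{Sa} asks for algebraic characterisations of these two properties. Corollary \ref{cor:iff} reduces the problem for the Rajchman property to virtually solvable groups, and the problem for power decay to groups that are virtually block triangular with conformal diagonal blocks.

\subsection{The self-similar case}

We turn to the systems omitted by Theorem \ref{thm:main}. In the plane, strong irreducibility alone does not even give the Rajchman property. Take $f_0(z)=z/(2+i)$ and $f_1(z)=z/(2+i)+1$ on $\C$, with equal weights. The rotation angle is an irrational multiple of $\pi$, so $\Gamma$ is strongly irreducible. Yet for every $N\ge0$,
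\[|\hmu((2-i)^N)|=\prod_{k<0}\big|\cos\big(\pi\operatorname{Re}(2+i)^k\big)\big|>0.\]
This is the classical Pisot obstruction, compare \cite{SX}. In higher dimensions it disappears.

\begin{cor}\label{cor:three}
Let $d\ge3$, let $\Gamma$ be strongly irreducible and suppose that $F$ is not a singleton. Then $\hmu(\xi)=O(\exp(-(\log|\xi|)^\theta))$ for some $\theta>0$. If the linear parts are projectively algebraic, then $\mu$ has power decay.
\end{cor}

For self-similar systems the Rajchman property here is contained in \cite{Ra}. When the rotations generate a dense subgroup of $\mathrm{SO}(d)$, the method of Lindenstrauss and Varj\'u \cite{LV} already gives sub-polynomial decay, and it gives power decay if the rotations have a spectral gap (see \cite{BKS,Sa}). Algebraic rotations have such a gap by \cite{BdS}.

With no arithmetic assumption we obtain power decay for all but very few translations. Write $\cA=\{0,\dots,\ell\}$ and move the origin to the fixed point of $f_0$, so that $b_0=0$. The translations then form a vector $b\in\cB=(\R^d)^\ell$, and we write $\mu=\mu_b$. If $\Gamma$ is irreducible, its commutant $\D$ is isomorphic to $\R$, $\C$ or the quaternions. For $z\in\D\setminus\{0\}$ the measure $\mu_{zb}$ is the image of $\mu_b$ under $z$, so power decay depends only on the line $\D b$.

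\begin{theorem}\label{thm:translations}
Fix the weights and the linear parts, and suppose that $\Gamma$ is irreducible. The lines $\D b$ for which $\mu_b$ does not have power decay form a set of Hausdorff dimension zero in the projective space of $\D$-lines of $\cB$.
\end{theorem}

One case of the non-proximal conjecture in dimension $d\ge3$ is thus left open: self-similar systems whose linear parts are not projectively algebraic and whose translations lie in this zero-dimensional set. For them we prove only the stretched exponential bound of Corollary \ref{cor:three}.

\subsection{Method and related work}

Instead of renewal theory, we follow the scheme of averaging, flattening and separation of Baker, Khalil and Sahlsten \cite{BKS}, which has its roots in work of Kaufman \cite{Ka}. Self-affinity bounds $|\hmu(\xi)|$ by its average along a random walk started at $\xi$. The frequencies where $\hmu$ is large are sparse, and the walk is too spread out to stay among them.

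Sparseness was proved by Kaufman \cite{Ka} and Tsujii \cite{Ts} for self-similar measures on the line, and by Khalil \cite{Kh} for measures that do not concentrate near hyperplanes at small scales. Small pieces of a self-affine measure can be very flat, so we give a direct proof which covers every self-affine measure not carried by a hyperplane. It combines a cancellation argument in the spirit of Dolgopyat \cite{Do} with a count of Erd\H{o}s--Kahane type. The sources of the random walk estimates are indicated in Section \ref{sec:tools}.

\section{Preliminaries on self-affine geometry}

\subsection{Symbolic notation}

Put $e(t)=e^{-2\pi it}$, $\rho=\max_j\|A_j\|<1$ and $\Lambda=\max_j\|A_j^{-1}\|>1$. For $w\in\cA^n$ write
\[f_w=f_{w_1}\circ\dots\circ f_{w_n}=A_w+b_w,\qquad p_w=p_{w_1}\cdots p_{w_n},\qquad B_w=A_w^\top.\]
Thus $B_w=B_{w_n}\cdots B_{w_1}$. For the maps $g_j$ introduced below we use this same order, $g_w=g_{w_n}\circ\dots\circ g_{w_1}$. Let $\Prob_n$ be the probability measure on $\cA^n$ with weights $p_w$. For continuous $u:F\to\C$, self-affinity gives
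\begin{equation}\label{eq:selfaffine}
\int u(x)e(\xi\cdot x)\,d\mu(x)=\sum_{w\in\cA^n}p_w\,e(\xi\cdot b_w)\int u(f_wx)\,e(B_w\xi\cdot x)\,d\mu(x),
\end{equation}
and in particular
\begin{equation}\label{eq:average}
|\hmu(\xi)|\le\sum_{w\in\cA^n}p_w|\hmu(B_w\xi)|.
\end{equation}
The span of $F-F$ is $\Gamma$-invariant. So if $\Gamma$ is irreducible and $F$ is not a singleton, then $F$ lies in no affine hyperplane.

On the projective space $\PP(V)$ of a Euclidean space we use the metric $\dist([x],[y])=|x\wedge y|/(|x||y|)$. Note that $\dist([x],[y])\le|x-y|/|x|$.

\subsection{Conformal and solvable subspaces}\label{sec:subspaces}

The first lemma is a standard argument of Furstenberg \cite{Fu}.

\begin{lemma}\label{lma:furstenberg}
If a group $G<\GL(V)$ preserves a Borel probability measure $\nu$ on $\PP(V)$, then $V$ has a conformal subspace.
\end{lemma}

\begin{proof}
Let $k$ be the least dimension of a subspace $U$ with $\nu(\PP(U))>0$. Distinct $k$-dimensional subspaces meet in a null set. Hence their largest measure is attained, and by finitely many of them. The stabiliser $H$ of such a subspace $U$ has finite index. It preserves $\nu|_{\PP(U)}$, which vanishes on proper subspaces of $U$.

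Suppose that $H$ is unbounded in $\PGL(U)$. Then suitable scalar multiples of some $h_n|_U$, $h_n\in H$, converge to a non-zero singular map $h$. We have $h_nx\to hx$ outside the null set $\PP(\ker h)$, so $\nu|_{\PP(U)}$ is carried by $\PP(hU)$, a contradiction. Thus the maps $|\det g|_U|^{-1/k}g|_U$, $g\in H$, form a bounded group, and this group preserves an inner product.
\end{proof}

Let $\FF$ be the free group on $\cA$. A family of invertible matrices $g_j$ is the same as a representation $\pi$ of $\FF$. Call $\pi:\FF\to\GL(m,\C)$ \emph{degenerate} if some finite index subgroup of $\FF$ preserves a non-zero subspace of $\C^m$ and acts on it as a solvable group. A real representation is called degenerate if its complexification is.

\begin{lemma}\label{lma:delta}
There is a normal subgroup $\FF_0$ of finite index in $\FF$, whose second derived subgroup $\Delta$ has the following property. For $1\le m\le d$, a representation $\pi:\FF\to\GL(m,\C)$ is degenerate if and only if $\pi(\Delta)$ fixes a non-zero vector.
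\end{lemma}

\begin{proof}
By Jordan's theorem there is $J$ such that every finite subgroup of $\GL(d^2,\C)$ has an abelian subgroup of index at most $J$. Let $\FF_0$ be the intersection of the finitely many subgroups of $\FF$ of index at most $dJ$. The fixed space of $\Delta$ is $\FF$-invariant and $\FF_0$ acts solvably on it. This gives one implication.

Conversely, let $\pi$ be degenerate. By the Lie--Kolchin theorem some finite index subgroup, which we may take to be normal, has a common eigenvector. Its at most $m$ joint eigenspaces are permuted by $\FF$. The stabiliser of one of them, say $U$, has index at most $d$ and has finite image in $\PGL(U)<\GL(\operatorname{End}U)$. So $\FF_0$ has abelian image in $\PGL(U)$, and $\Delta$ acts trivially on $U$.
\end{proof}

Apply this to the matrices $B_j$. Put $W'_0=\{0\}$, let $W'_{i+1}/W'_i$ be the fixed space of $\Delta$ in $\R^d/W'_i$, and let $W'$ be the final term. Then $\FF_0$ acts solvably on $W'$, while $\R^d/W'$ is zero or non-degenerate. Hence $W'$ contains every invariant subspace on which $G$ is virtually solvable. This shows that $\Ws$ exists and equals $W'$.

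Since $\Delta\subset[\FF,\FF]$, multiplying the $B_j$ by scalars does not change the action of $\Delta$. So for projectively algebraic linear parts, $\Ws$ is defined over a real number field, and in a suitable basis the induced maps on $\R^d/\Ws$ are again projectively algebraic.

\section{Flattening and non-concentration estimates}\label{sec:tools}

The main results rest on two propositions. We state them here and prove them in Sections \ref{sec:flat} and \ref{sec:walk}. A set is \emph{$r$-separated} if its distinct points are at distance at least $r$.

\begin{prop}[Flattening]\label{prop:flat}
Suppose that $F$ is not contained in an affine hyperplane. There are $C_0,c_0>0$ such that, for all $q\ge2$, $R\ge2$ and every $1$-separated set $E\subset\R^d$ of diameter at most $R$,
\[\sum_{\xi\in E}|\hmu(\xi)|^q\le R^{\,\eps(q)},\qquad\text{where }\eps(q)=C_0e^{-c_0q}.\]
\end{prop}

Let $\cQ$ be the partition of $\R^d$ into the cubes $k+[0,1)^d$, $k\in\Z^d$. Sorting the cubes by the class of $k$ modulo $2$, we obtain
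\begin{equation}\label{eq:cubes}
\sum_{Q\in\cQ}\ \sup_{\xi\in Q,\ |\xi|\le R}|\hmu(\xi)|^q\le2^d(2R)^{\eps(q)},
\end{equation}
where an empty supremum is zero.

\begin{prop}[Non-concentration]\label{prop:walk}
Let $V$ be a Euclidean space with $1\le\dim V\le d$, and let $g_j\in\GL(V)$, $j\in\cA$. Assume one of the following:
\begin{itemize}
\item[(i)] $V$ has no conformal subspace for the group generated by the $g_j$;
\item[(ii)] the representation defined by the $g_j$ is non-degenerate;
\item[(iii)] it is non-degenerate, and the $g_j$ are projectively algebraic in some basis.
\end{itemize}
Then there are $C,c,\lambda>0$ and $\beta\ge1$, with $\beta=1$ in cases \textup{(i)} and \textup{(iii)}, such that for all $n\ge1$ and $x,y\in\PP(V)$,
\[\Prob_n\{w:\dist(g_wx,y)\le\delta_n\}\le Ce^{-cn},\qquad\text{where }\delta_n=\exp(-\lambda n^\beta).\]
\end{prop}

\begin{remark}
Given Lemma \ref{lma:furstenberg}, case (i) is an instance of the regularity theory of Gorodetski, Kleptsyn and Monakov \cite{GKM}. We include a short proof, which also serves the other cases. Cases (ii) and (iii) follow Breuillard's derivation of weak Diophantine properties from the strong Tits alternative and an effective Nullstellensatz \cite{Br}. For uniform anti-concentration on general subvarieties of semisimple groups, see Becker and Breuillard \cite{BB}. Theorem \ref{thm:main} needs only case (i).
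\end{remark}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{thm:general}}

Let $W=\Wc$ in part (i) and $W=\Ws$ in parts (ii) and (iii). We may assume that $W\ne\R^d$ and that $R=|\xi|$ is large. Give $V=\R^d/W$ the quotient norm, and let $g_j$ be the map induced by $B_j$. Then $\|g_j^{-1}\|\le\Lambda$, and the corresponding case of Proposition \ref{prop:walk} applies. Put
\[a=\frac{\log(1/\rho)}{8\log\Lambda}\in(0,1/8].\]

\emph{Frequencies close to $W$.} Suppose that $\xi=\eta+\zeta$ with $\eta\in W$ and $|\zeta|<R^a$. Let $n=\lceil2a\log R/\log(1/\rho)\rceil$, so that $\rho^n\le R^{-2a}$ and $\Lambda^n\le\Lambda R^{1/4}$. For every $w\in\cA^n$ we have
\[|B_w\zeta|\le R^{-a},\qquad B_w\eta\in W,\qquad|B_w\eta|\ge\Lambda^{-n}R/2\ge R^{1/2}.\]
As $\hmu$ is Lipschitz, \eqref{eq:average} gives $|\hmu(\xi)|\le M_W(R^{1/2})+O(R^{-a})$.

\emph{Frequencies far from $W$.} Suppose now that the image $v$ of $\xi$ in $V$ has $|v|\ge R^a$. Let $n$ be the largest integer with $\sqrt d\,\Lambda^nR^{-a}\le\delta_n$. Then $n\ge c_1(\log R)^{1/\beta}$ for a constant $c_1>0$. If $w,w'\in\cA^n$ and $B_w\xi$, $B_{w'}\xi$ lie in the same cube of $\cQ$, then
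\[\dist([g_wv],[g_{w'}v])\le\frac{\sqrt d}{|g_wv|}\le\sqrt d\,\Lambda^nR^{-a}\le\delta_n.\]
Hence $\Prob_n\{w:B_w\xi\in Q\}\le Ce^{-cn}$ for every $Q\in\cQ$. Since $|B_w\xi|\le R$, Jensen's inequality together with \eqref{eq:average} and \eqref{eq:cubes} yields
\begin{equation}\label{eq:key}
|\hmu(\xi)|^q\le\sum_{w\in\cA^n}p_w|\hmu(B_w\xi)|^q\le2^dC\,(2R)^{\eps(q)}\exp\big(-cc_1(\log R)^{1/\beta}\big).
\end{equation}
If $\beta=1$, fix $q$ with $\eps(q)\le cc_1/2$. Then $\hmu(\xi)=O(R^{-cc_1/(2q)})$, which proves (i) and (iii). In general take $q=c_0^{-1}\log\log R$. Then $(2R)^{\eps(q)}$ is bounded, and \eqref{eq:key} gives (ii) for any $\theta<1/\beta$. \qed

\subsection{Proof of Corollary \ref{cor:three}}

Passing to orthogonal complements shows that $G$ is strongly irreducible. So $\Ws$ is $\{0\}$ or $\R^d$. In the second case a finite index subgroup of $G$ has a common complex eigenvector. Its real and imaginary parts span a subspace of dimension at most $2$ with finite $G$-orbit, which is impossible for $d\ge3$. Thus $\Ws=\{0\}$, and Theorem \ref{thm:general} applies. \qed

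\subsection{A single measure for all translations}

Let $\Gamma$ be irreducible and normalise $b_0=0$. Then $F$ is a singleton only for $b=0$, and $\diam F\le2|b|/(1-\rho)$. Let $\cE$ be the real matrix algebra generated by the $A_j$. It contains $\Gamma$. On $\cE^\ell$, with the Hilbert--Schmidt norm, consider the contractions
\[\tilde f_j(Y)=A_jY+I_j,\qquad j\in\cA.\]
Here $A_j$ multiplies each coordinate on the left, $I_0=0$, and for $j\geq1$ the vector $I_j$ has the identity matrix in position $j$ and zeros elsewhere. Let $\tilde\mu$ be the self-affine measure of this system with weights $p_j$. Its support contains $0$ and all the $I_j$. So its affine hull is a left $\cE$-submodule containing the $I_j$, and is therefore all of $\cE^\ell$.

Write $Yb=\sum_{j\ge1}Y_jb_j$. Since $\tilde f_j(Y)b=f_j(Yb)$, the map $Y\mapsto Yb$ sends $\tilde\mu$ to $\mu_b$. Define the bilinear map $T:\R^d\times\cB\to\cE^\ell$ by $\langle T(\xi,b),Y\rangle=\xi\cdot Yb$. Then
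\begin{equation}\label{eq:lift}
\widehat{\mu_b}(\xi)=\widehat{\tilde\mu}(T(\xi,b)).
\end{equation}
Irreducibility means that $\cE x=\R^d$ for $x\ne0$. By compactness of the unit spheres, there is $c>0$ such that
\begin{equation}\label{eq:irred}
\sup_{Z\in\cE,\ \|Z\|\le1}|\xi\cdot Zx|\ge c|\xi||x|,\qquad c|\xi||b|\le|T(\xi,b)|\le c^{-1}|\xi||b|.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

A conformal subspace of $\R^d$ has a finite $G$-orbit, so it could only be $\R^d$ itself. That would make $G$, and hence $\Gamma$, relatively compact in $\PGL(d,\R)$. So there is no conformal subspace.

The module $\cE^\ell$ embeds, column by column, in a direct sum of copies of the irreducible $\Gamma$-module $\R^d$. It is therefore itself such a direct sum, and the frequency space of $\tilde\mu$ is a direct sum of copies of the $G$-module $\R^d$. A conformal subspace of this sum would have a non-zero projection to one summand. That projection would be conformal, since a quotient of an action by similarities is an action by similarities.

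Hence $\Wc=\{0\}$ for $\tilde\mu$, and $\tilde\mu$ has power decay by Theorem \ref{thm:general}(i). This measure depends only on the $A_j$ and the $p_j$. The theorem now follows from \eqref{eq:lift}, \eqref{eq:irred} and $\diam F\le2|b|/(1-\rho)$. \qed

\subsection{Proof of Theorem \ref{thm:translations}}

We first show that $T(\xi,b)$ determines $\D b$ accurately. Suppose that $|b|=|b'|=1$, $|\xi|\ge R$ and $|T(\xi,b)-T(\xi',b')|=O(1)$.

The norm one elements of $\D$ form a compact group. Choose an inner product on $\cB$ invariant under this group, and let $\Pi$ be the orthogonal projection with kernel $\D b'$. It commutes with $\D$. By the density theorem $\cE$ is the full commutant of $\D$, so each of the $\ell$ coordinates of $\Pi$ is given by some $Y\in\cE^\ell$, with $\|Y\|=O(1)$ and $Yb'=0$. For $Z\in\cE$ with $\|Z\|\le1$,
\[|\xi\cdot ZYb|=|\langle T(\xi,b)-T(\xi',b'),ZY\rangle|=O(1).\]
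By \eqref{eq:irred}, $|Yb|=O(1/R)$. Thus $|\Pi b|=O(1/R)$, that is, the lines $\D b$ and $\D b'$ are at distance $O(1/R)$.

Given $\eps>0$, choose $q$ with $\eps(q)\le\eps$ in Proposition \ref{prop:flat} for $\tilde\mu$. Let $\Omega_i$ be the set of lines $\D b$, $|b|=1$, such that $|\widehat{\mu_b}(\xi)|\ge2^{-\eps i/q}$ for some $\xi$ with $2^i\le|\xi|\le2^{i+1}$. By \eqref{eq:cubes}, \eqref{eq:lift} and \eqref{eq:irred}, the corresponding points $T(\xi,b)$ lie in $O(2^{2\eps i})$ unit cubes. So $\Omega_i$ is covered by $O(2^{2\eps i})$ balls of radius $O(2^{-i})$. A line without power decay belongs to infinitely many $\Omega_i$. These lines therefore form a set of Hausdorff dimension at most $2\eps$, and $\eps$ is arbitrary. \qed

\section{Proof of the flattening estimate}\label{sec:flat}

\subsection{A majorant for the Fourier transform}

Translating $\mu$ does not change $|\hmu|$, so we assume that $0\in F$. Then $b_w=f_w(0)\in F$ for every word $w$. Let $D=\diam F$, and fix $r\in(0,1]$ with $\Lambda rD<1$.

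If $0<|\eta|\le\Lambda r$ and $|\hmu(\eta)|=1$, then $\eta\cdot x$ is constant modulo $1$ on $F$. It varies by less than $1$ there, so it is constant, contrary to the hypothesis on $F$. Hence
\[\gamma:=\max_{r\le|\eta|\le\Lambda r}|\hmu(\eta)|<1.\]
Fix $\tau>0$ with
\begin{equation}\label{eq:tau}
\sqrt{(1+\gamma)/2}+\tau D<1.
\end{equation}
For Lipschitz $u:F\to\C$ let $\|u\|_\tau=\max\{\sup|u|,\ \Lip(u)/\tau\}$, and define
\[\Phi(\xi)=\sup_{\|u\|_\tau\le1}\Big|\int u(x)e(\xi\cdot x)\,d\mu(x)\Big|.\]
Then $|\hmu|\le\Phi\le1$. Let $\cP$ be the operator $\cP\varphi(\xi)=\sum_jp_j\varphi(B_j\xi)$. Since $\|u\circ f_j\|_\tau\le\|u\|_\tau$, identity \eqref{eq:selfaffine} gives $\Phi\le\cP\Phi$, and so
\begin{equation}\label{eq:sub}
\Phi^2\le\cP(\Phi^2).
\end{equation}

\subsection{Cancellation at one of two nearby frequencies}

\begin{lemma}\label{lma:cancel}
There are $L\ge1$ and $\kappa\in(0,1)$ such that, whenever $r\le|\xi-\xi'|\le\Lambda r$, the inequality
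\begin{equation}\label{eq:loss}
\Phi^2\le(1-\kappa)\,\cP^L(\Phi^2)
\end{equation}
holds at one at least of the points $\xi,\xi'$.
\end{lemma}

\begin{proof}
The implied constants below do not depend on $L$, $\xi$ or $\xi'$, and all sums are over $w\in\cA^L$. By symmetry we may assume that
\[S^2:=\cP^L(\Phi^2)(\xi)\le\cP^L(\Phi^2)(\xi').\]
Put $z_w=e(\xi\cdot b_w)\hmu(B_w\xi)$. Then $\sum p_w|z_w|^2\le S^2$ and $\sum p_w\Phi(B_w\xi)\le S$.

Let $|\eta|\le\Lambda r$ and $\|u\|_\tau\le1$. The function $v(x)=u(x)e(\eta\cdot x)$ has Lipschitz constant at most $\tau+2\pi\Lambda r$, so $\|v\circ f_w-v(b_w)\|_\tau=O(\rho^L)$. By \eqref{eq:selfaffine} and the definition of $\Phi$,
\[\Big|\int u(x)e((\xi+\eta)\cdot x)\,d\mu(x)-\sum p_wu(b_w)e(\eta\cdot b_w)z_w\Big|=O(\rho^L)S.\]
Moreover $|u(b_w)-u(0)|\le\tau D$ and $|u(0)|\le1$. Taking the supremum over $u$, we get
\begin{equation}\label{eq:frozen}
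\Phi(\xi+\eta)\le\Big|\sum p_we(\eta\cdot b_w)z_w\Big|+(\tau D+O(\rho^L))S.
\end{equation}

Now let $\eta=\xi'-\xi$. In the Hilbert space $L^2(\Prob_L)$ consider the unit vectors $\chi_w=1$ and $\chi'_w=e(-\eta\cdot b_w)$. Since $\hmu(\eta)=\sum p_we(\eta\cdot b_w)\hmu(B_w\eta)$ and $\hmu(B_w\eta)=1+O(\rho^L)$, we have $|\langle\chi,\chi'\rangle|\le\gamma+O(\rho^L)$. The Gram matrix of $\chi,\chi'$ has norm $1+|\langle\chi,\chi'\rangle|$, so
\[|\langle z,\chi\rangle|^2+|\langle z,\chi'\rangle|^2\le(1+\gamma+O(\rho^L))S^2.\]
Using \eqref{eq:frozen} with $0$ and with $\eta$, we conclude that
\[\min\{\Phi(\xi),\Phi(\xi')\}\le\Big(\sqrt{(1+\gamma)/2}+\tau D+O(\rho^L)\Big)S.\]
By \eqref{eq:tau} the bracket is less than $1$ once $L$ is large. As $S^2$ is the smaller of the two values of $\cP^L(\Phi^2)$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:flat}}

We first convert the loss over $L$ steps into a loss over one step. Let
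\[\Psi=\frac1L\sum_{i=0}^{L-1}\cP^i(\Phi^2).\]
By \eqref{eq:sub} the functions $\cP^i(\Phi^2)$ increase with $i$. Hence
\[|\hmu|^2\le\Psi\le\cP\Psi\le\cP^L(\Phi^2)\le1.\]
At a point where \eqref{eq:loss} holds,
\[\cP\Psi-\Psi=\frac{\cP^L(\Phi^2)-\Phi^2}{L}\ge\frac\kappa L\,\cP^L(\Phi^2)\ge\frac\kappa L\,\cP\Psi.\]
Put $\vartheta=1-\kappa/L$ and $s=q/2\ge1$. By Jensen's inequality, $\Psi^s\le\cP(\Psi^s)$ everywhere, and $\Psi^s\le\vartheta^s\cP(\Psi^s)$ wherever \eqref{eq:loss} holds.

Let $N(R)$ be the supremum of $\sum_{\xi\in E}\Psi(\xi)^s$ over all $r$-separated sets $E$ of diameter at most $R$. Given such a set, let $E_0$ consist of its points at which \eqref{eq:loss} fails. By Lemma \ref{lma:cancel}, $E_0$ is $\Lambda r$-separated. A ball of radius $\Lambda r$ contains at most $K=\lceil(2\Lambda+1)^d\rceil$ points of $E$. So a greedy colouring splits $E\setminus E_0$ into $\Lambda r$-separated sets $E_1,\dots,E_K$. Each set $B_jE_i$ is $r$-separated and has diameter at most $\rho R$. Therefore
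\begin{align*}
\sum_{\xi\in E}\Psi(\xi)^s&\le\sum_jp_j\Big(\sum_{\xi\in B_jE_0}\Psi(\xi)^s+\vartheta^s\sum_{i=1}^K\sum_{\xi\in B_jE_i}\Psi(\xi)^s\Big)\\
&\le(1+K\vartheta^s)N(\rho R).
\end{align*}
Thus $N(R)\le(1+K\vartheta^s)N(\rho R)$, while $N(R)\le1$ for $R<r$. For $R\ge2$, iterating $O(\log R)$ times gives $N(R)\le R^{C_0\vartheta^s}$ with $C_0$ independent of $s$. Since $r\le1$ and $|\hmu|^q\le\Psi^s$, the proposition holds with $c_0=\frac12\log(1/\vartheta)$. \qed

\section{Proof of the non-concentration estimates}\label{sec:walk}

\subsection{Walks without an invariant mean}\label{sec:mean}

Let $g_j$, $j\in\cA$, be bijections of a set $X$. Let $\cC$ be either the space $\ell^\infty(X)$ of bounded real functions or, when $X$ is a compact metric space and the $g_j$ are homeomorphisms, the space $C(X)$. A \emph{mean} is a positive linear functional $\nu$ on $\cC$ with $\nu(1)=1$.

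\begin{lemma}\label{lma:kernel}
Suppose that no mean is invariant under all the $g_j$. Then there are $L\ge1$, $\sigma\in(0,1)$ and functions $h_u\in\cC$, $u\in\cA^L$, such that $h_u\ge p_u/2$ and
\[\sum_uh_u(x)=1,\qquad\sum_u\frac{p_u^2}{h_u(g_ux)}\le\sigma\qquad\text{for all }x\in X.\]
\end{lemma}

\begin{proof}
For each $L$ consider the linear space of functions
\[\sum_{u\in\cA^L}p_u\,\varphi_u\circ g_u,\qquad\text{where }\varphi_u\in\cC\text{ and }\sum_up_u\varphi_u=0.\]
Suppose that it contains no function with positive infimum. By the Hahn--Banach theorem some mean $\nu$ vanishes on it. Taking only two of the $\varphi_u$ non-zero, we see that $g_u\nu$ does not depend on $u\in\cA^L$. The $g_j$ are invertible, so for each $k\le L$ the mean $\nu_k=g_u\nu$ does not depend on $u\in\cA^k$ either. Then $g_j\nu_k=\nu_{k+1}$ for $k<L$, and every $g_j$ moves $\frac1L\sum_{k<L}\nu_k$ by at most $2/L$ in norm. If this happened for all $L$, a weak-$*$ cluster point would be an invariant mean.

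So for some $L$ there are $\varphi_u$ with $\sum p_u\varphi_u=0$ and $\sum p_u\varphi_u\circ g_u\ge1$. Put $h_u=p_u(1+t\varphi_u)$. Then $\sum h_u=1$ and $\sum p_u^2/h_u(g_ux)\le1-t+O(t^2)$ uniformly in $x$. It remains to take $t>0$ small.
\end{proof}

We regard the $h_u$ as transition probabilities of a backward walk. For a word $w=u_1\cdots u_k$ with $u_i\in\cA^L$ and for $y\in X$, set
\[y_k=y,\qquad y_{i-1}=g_{u_i}^{-1}y_i,\qquad h_w(y)=\prod_{i=1}^kh_{u_i}(y_i).\]
Summing over $u_1,u_2,\dots$ in turn gives $\sum_wh_w(y)=1$. When $y=g_wx$ we have $y_i=g_{u_1\cdots u_i}x$, so summing over $u_k,u_{k-1},\dots$ in turn gives $\sum_wp_w^2/h_w(g_wx)\le\sigma^k$. By the Cauchy--Schwarz inequality, every $S\subset\cA^{kL}$ satisfies
\begin{equation}\label{eq:schur}
\Prob_{kL}(S)^2\le\sigma^k\sum_{w\in S}h_w(g_wx).
\end{equation}
In particular $\Prob_{kL}\{w:g_wx=y\}\le\sigma^{k/2}$. Conditioning on the first $n-L\lfloor n/L\rfloor$ letters, we obtain $C,c>0$ with
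\begin{equation}\label{eq:exact}
\Prob_n\{w:g_wx=y\}\le Ce^{-cn}\qquad\text{for all }n\ge1,\ x,y\in X.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:walk}, case \textup{(i)}]
Take $X=\PP(V)$ and $\cC=C(X)$. By Lemma \ref{lma:furstenberg} there is no invariant mean. Choose $\eps>0$ such that $h_u(z)\le\sigma^{-1/2}h_u(z')$ for all $u$ whenever $\dist(z,z')\le\eps$. Let $\Lambda_1\ge1$ be a Lipschitz constant for all the $g_j^{-1}$ on $X$.

Let $S$ be the set of $w\in\cA^{kL}$ with $\dist(g_wx,y)\le\eps\Lambda_1^{-kL}$. For $w\in S$ the backward orbits of $g_wx$ and of $y$ along $w$ stay $\eps$-close, so $h_w(g_wx)\le\sigma^{-k/2}h_w(y)$. By \eqref{eq:schur}, $\Prob_{kL}(S)\le\sigma^{k/4}$. Conditioning on the first letters handles general $n$, and any $\lambda$ with $e^{-\lambda}\le\min\{\eps,1\}/\Lambda_1$ will do.
\end{proof}

This completes the proofs of Theorem \ref{thm:main}, Theorem \ref{thm:general}(i) and Theorem \ref{thm:translations}.

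\subsection{A uniform bound for exact coincidences}

We use Breuillard's strong Tits alternative \cite[Theorem 1.1]{Br}. It states that for each $k$ there is $N(k)$ with the following property. If a finite symmetric set $\Sigma\subset\GL(k,\C)$ contains the identity and generates a group that is not virtually solvable, then $\Sigma^{N(k)}$ contains two elements that freely generate a non-abelian free group.

\begin{lemma}\label{lma:uniform}
Let $1\le m\le d$. The bound \eqref{eq:exact} holds on $\PP(\C^m)$ for all non-degenerate representations $\pi:\FF\to\GL(m,\C)$, with constants independent of $\pi$.
\end{lemma}

\begin{proof}
Let $X$ be a disjoint union of copies of $\PP(\C^m)$, one for each non-degenerate $\pi$, with $\FF$ acting on that copy through $\pi$. By Section \ref{sec:mean} it suffices to show that $\ell^\infty(X)$ has no invariant mean.

Suppose that it has one. Day's convexity argument gives finitely supported probability measures $\nu$ on $X$ with $\sum_j\|g_j\nu-\nu\|_1$ arbitrarily small. This quantity is an average of the same quantities for the normalised restrictions of $\nu$ to the copies. So there are non-degenerate $\pi_i$ and finitely supported probability measures $\nu_i$ on $\PP(\C^m)$ such that $\|\pi_i(g)\nu_i-\nu_i\|_1\to0$ for every $g\in\FF$.

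Let $k$ be the least dimension for which $\limsup_i\max_{\dim U=k}\nu_i(\PP(U))>0$. Passing to a subsequence, choose $k$-dimensional subspaces $U_i$ with $\nu_i(\PP(U_i))\to a>0$. Fix an integer $M>1/a$. The translates of $U_i$ by elements of $\FF$ of length at most $M$ have mass $a+o(1)$, and distinct ones intersect in mass $o(1)$. For large $i$ there are therefore fewer than $M$ such translates. The set of translates by elements of length at most $l$ must then stop growing at some $l<M$, so the whole orbit of $U_i$ has fewer than $M$ elements. Passing to a further subsequence, all the $U_i$ have the same finite index stabiliser $H<\FF$. Fix a finite symmetric generating set $\Sigma$ of $H$ containing the identity.

Since $\pi_i$ is non-degenerate, $k\ge2$ and the image of $H$ in $\PGL(U_i)<\GL(k^2,\C)$ is not virtually solvable. So $\Sigma^{N(k^2)}$ contains elements $s_i,t_i$ whose images freely generate a free group.

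The normalised restriction of $\nu_i$ to $\PP(U_i)$ is asymptotically invariant under each element of $H$, and gives mass $o(1)$ to proper subspaces, uniformly. Its $(k+1)$-fold product thus gives mass $1-o(1)$ to the set of projective frames of $U_i$. Restricting and normalising, we obtain probability measures $\omega_i$ on frames with
\[\|s_i\omega_i-\omega_i\|_1+\|t_i\omega_i-\omega_i\|_1\to0.\]
But $\PGL(U_i)$ acts freely on frames. The usual paradoxical decomposition of a free group, copied to each orbit, gives disjoint sets $X_1,\dots,X_4$ such that both $X_1\cup s_iX_2$ and $X_3\cup t_iX_4$ contain all frames. The displayed sum is therefore at least $1$, a contradiction.
\end{proof}

\subsection{From exact to approximate coincidences}

We use the arithmetic Nullstellensatz of Krick, Pardo and Sombra \cite[Theorem 1]{KPS}. The \emph{height} of an integer polynomial is the logarithm of the largest absolute value of its coefficients. Let $P_1,\dots,P_s\in\Z[x_1,\dots,x_k]$ have degree at most $D$, height at most $h$, and no common complex zero. Then there are a non-zero integer $a$ and integer polynomials $Q_i$ with
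\begin{equation}\label{eq:bezout}
a=Q_1P_1+\dots+Q_sP_s,
\end{equation}
where each $Q_i$ has degree at most $4kD^k$ and height at most
\[4k(k+1)D^k\big(h+\log s+(k+7)\log((k+1)D)\big).\]

\begin{proof}[Proof of Proposition \ref{prop:walk}, cases \textup{(ii)} and \textup{(iii)}]
Identify $V$ with $\R^m$, using in case (iii) the given basis. This changes distances by a bounded factor, which is absorbed by increasing $\lambda$. Write $x=[v]$, where $v_l=1=\max_i|v_i|$ for some $l$. Let $S$ be the set of $w\in\cA^n$ with $\dist(g_wx,y)\le\delta_n$. We may assume that it contains a word $w'$. Then
\begin{equation}\label{eq:wedge}
|g_wv\wedge g_{w'}v|\le e^{O(n)}\delta_n\qquad\text{for all }w\in S.
\end{equation}
Here and below, the implied constants depend only on the $g_j$.

\emph{Case} (ii). By Lemma \ref{lma:delta}, finitely many of the matrices $\pi(g)-I$, $g\in\Delta$, have trivial common kernel. Stack them and choose a non-zero $m\times m$ minor. It is the value at $(g_j,g_j^{-1})_j$ of an integer polynomial $P$, and every complex representation at which $P$ does not vanish is non-degenerate. Consider the following system in unknown matrices $G_j,H_j$, a vector $z$ and a scalar $t$:
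\[G_jH_j=I,\qquad tP((G_j,H_j)_j)=1,\qquad z_l=1,\qquad G_wz\wedge G_{w'}z=0\quad(w\in S).\]
A complex solution gives a non-degenerate representation in which all the words of $S$ send $[z]$ to the same point. Then $\Prob_n(S)\le Ce^{-cn}$ by Lemma \ref{lma:uniform}.

Suppose instead that there is no solution. The number $k$ of unknowns is fixed, while $D$, $h$ and $\log s$ are $O(n)$. So \eqref{eq:bezout} holds with $Q_i$ of degree $O(n^k)$ and height $O(n^{k+1})$. Evaluate it at $G_j=g_j$, $H_j=g_j^{-1}$, $z=v$ and $t=1/P((g_j,g_j^{-1})_j)$. This point is bounded and satisfies the first three groups of equations exactly. By \eqref{eq:wedge},
\[1\le|a|\le\exp(O(n^{k+1}))\,\delta_n.\]
This is false for all $n\geq 1$ if $\beta=k+1$ and $\lambda$ is large enough.

\emph{Case} (iii). Scalar factors affect neither the projective action nor degeneracy. So we may assume that the entries of the $g_j$ lie in $\Z[\zeta]$ for a real algebraic integer $\zeta$, with minimal polynomial $P_\zeta$. Then $g_w=G_w(\zeta)$, where $G_w(t)$ is a matrix of integer polynomials of degree less than $\deg P_\zeta$ and of height $O(n)$. Consider the system
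\[P_\zeta(t)=0,\qquad z_l=1,\qquad G_w(t)z\wedge G_{w'}(t)z=0\quad(w\in S).\]
A solution corresponds to a Galois conjugate of $\pi$. This conjugate is non-degenerate, because Galois conjugation preserves the non-vanishing of the minor above. Again Lemma \ref{lma:uniform} bounds $\Prob_n(S)$.

If there is no solution, apply \eqref{eq:bezout}, now with $D=O(1)$ and $h,\log s=O(n)$. Evaluating at $(\zeta,v)$ gives $1\le e^{O(n)}\delta_n$. This is false if $\beta=1$ and $\lambda$ is large enough.
\end{proof}

\end{document}
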